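\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\Z}{\mathbb Z}

\title{The Exact Order of the Waste in Packing and Covering\\ a Large Square with Unit Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wang, Dong and Li showed in 2016 that a square of side $x$ can be packed, and also covered, by unit squares with waste $O(x^{5/8})$. For packing, McClenagan and Bui have since reached $O(x^{3/5})$, while the lower bound has stayed at the $x^{1/2}$ of Roth and Vaughan. We prove that $3/5$ is the true exponent in both problems. If $x$ is a large non-integer and $s=\lceil x\rceil-x\ge x^{-1/4}$, the least packing waste has order $\min\{x(1-s),\,x^{3/5}s^{2/5}\}$ and the least covering waste has order $x^{3/5}s^{2/5}$. In particular, $n^2+\Theta(n^{3/5})$ unit squares are needed to cover a square of side slightly greater than $n$.
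\end{abstract}

\section{Introduction}

Let $W(x)$ be the least area left empty when non-overlapping unit squares are placed in a square of side $x$. Erd\H{o}s and Graham \cite{EG} discovered that slightly tilted squares give $W(x)=O(x^{7/11})$. Dually, let $x^2+W'(x)$ be the least number of unit squares that cover the large square. Karabash and Soifer \cite{KS} proved the same bound for $W'(x)$. As in \cite{KS,WDL}, we speak of the Packing and the Covering Waste Problem.

Both bounds were lowered to $O(x^{(3+\sqrt2)/7}\log x)$ by Chung and Graham \cite{CG09}, and then to $O(x^{5/8})$ by Wang, Dong and Li \cite{WDL}. The estimate $W(x)=O(x^{3/5})$ was stated in \cite{CG20}, but that proof contains an error \cite{AB}. It was established independently by McClenagan \cite{Mc} and Bui \cite{Bui}. In the other direction, Roth and Vaughan \cite{RV} proved in 1978 that $W(x)\gg(x\|x\|)^{1/2}$ when $x(x-\lfloor x\rfloor)>1/6$, where $\|x\|$ is the distance to the nearest integer. We know of no comparable lower bound for covering. Soifer's question \cite{Soi}, whether $n^2+O(1)$ unit squares can cover a square of side greater than $n$, is reported as open in \cite{Sri}.

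Here we close the gap in both problems. For all large $x$ we prove $W'(x)=O(x^{3/5})$. For large non-integer $x$, with $r=x-\lfloor x\rfloor$ and $s=1-r$, we prove
\begin{equation}\label{main}
W(x)\asymp\min\{xr,\ x^{3/5}s^{2/5}\},\qquad W'(x)\asymp x^{3/5}s^{2/5}\qquad\text{whenever } s\ge x^{-1/4}.
\end{equation}
For example, $W(n+\frac12)$ and $W'(n+\frac12)$ both have order $n^{3/5}$. We do not determine the order in the remaining short intervals $0<s<x^{-1/4}$.

The lower bounds are the main contribution. Like Roth and Vaughan, we follow chains of squares across the container, and see that a non-integer side forces them to tilt. The new point is that two neighbouring chains lose almost the same height through tilting. Hence the centres of the squares are locally close to a translate of $\Z^2$, and a stable form of Keller's theorem \cite{Kel} then limits the tilt. The upper bounds adapt the quadrilaterals of Bui and McClenagan to coverings and to small $s$. All proofs are self-contained.

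\section{Preliminary}

We write $|A|$ for the area of a region $A$. Let $W(A)$ be $|A|$ minus the largest number of unit squares that can be packed in $A$, and let $W'(A)$ be the smallest number of unit squares covering $A$, minus $|A|$. Both are subadditive under dissection. Squares are closed, points are written $p=(p_1,p_2)$, and $B(p,R)$ is a disc. The constants in $O$, $\ll$ and $\asymp$ are absolute, and $x$ is a sufficiently large non-integer.

Fix a packing or a covering of $Q=[0,x]^2$. The exterior of $Q$ splits into the quadrants
\[
[0,\infty)\times(-\infty,0],\quad [x,\infty)\times[0,\infty),\quad(-\infty,x]\times[x,\infty),\quad(-\infty,0]\times(-\infty,x].
\]
Tile each with the unit grid based at its corner, and add these \emph{exterior squares} to the family. Let $M(p)$ count the squares containing $p$, and put
\[
e=|M-1|,\qquad E=\int_{\mathbb R^2}e,\qquad \varepsilon(z)=\int_{B(z,10)}e .
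\]
In either problem $E$ is the waste. A point is \emph{simple} if it is interior to one square and belongs to no other. Almost every non-simple point has $e\ge1$.

A square $S$ has a \emph{tilt} $\theta_S\in(-\pi/4,\pi/4]$ such that its sides are parallel to $u=(\cos\theta_S,\sin\theta_S)$ and $v=(-\sin\theta_S,\cos\theta_S)$. Let $d(S,S')$ be the distance from $\theta_S-\theta_{S'}$ to $\frac\pi2\Z$. For any point $p$ let $S(p)$ be a nearest square, with ties broken by a fixed enumeration. Write $c(p)=(c_1(p),c_2(p))$, $\theta(p)$, $u(p)$, $v(p)$ for its centre, tilt and side vectors, and put $d(p,q)=d(S(p),S(q))$. For a scale $\ell\ge10$ define
\[
G(p)=\int_{B(p,10\ell)}\bigl(e(q)+d(p,q)\bigr)\,dq .
\]

We need three local facts. The first says that a change of tilt costs waste. For packings, estimates like (a) go back to \cite{RV}; see also \cite{Bui2}.

\begin{lem}\label{tilt}
{\rm(a)} If $S$ and $S'$ meet $B(z,5)$, then $d(S,S')\ll\varepsilon(z)$.\quad {\rm(b)} $\int_{\mathbb R^2}G\ll\ell^3E$.
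\end{lem}

\begin{proof}
(a) We may assume that $\varepsilon=\varepsilon(z)$ is below any given absolute constant. Then only $O(1)$ squares meet $B(z,8)$. Mark their vertices and the intersection points of their non-parallel sides.

Choose $p,p'$ independently and uniformly in the discs of radius $1/4$ about the centres of $S,S'$. The probability that $p$ or $p'$ is within $2\rho$ of a given side is $O(\rho)$. The probability that the segment $pp'$ passes within $2\rho$ of a given point $a$ is $O(\sqrt\rho)$, because then either $|p-a|\le\sqrt\rho$, or $p'$ lies in a sector of angle $O(\sqrt\rho)$ with apex $p$. So, for a small absolute $\rho$, we can keep $p,p'$ more than $2\rho$ from all sides, and $pp'$ more than $2\rho$ from all marked points.

Consider the rectangle with axis $pp'$ and width $2\rho$. It contains no marked point and its two ends meet no side. Thus every side that meets it crosses it completely, and two such crossings are disjoint or equal. They cut it into a sequence of $O(1)$ trapezoids, inside each of which $M$ is constant. A trapezoid with $M\ne1$ has area at most $\varepsilon$, so the two cuts bounding it make an angle at most $\varepsilon/\rho^2$.

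Since $M$ is constant on $B(p,2\rho)$ and on $B(p',2\rho)$, and we may assume $\varepsilon<\rho^2$, the first and last trapezoids have $M=1$. They lie in $S$ and $S'$ respectively. List the trapezoids with $M=1$ in order. If two successive ones lie in different squares, a side of each square occurs among the cuts between them, so these squares have $d\ll\varepsilon$. The triangle inequality gives (a).

(b) If $|p-q|\le1$, then $d(p,q)\ll\varepsilon(p)$. This is trivial for $\varepsilon(p)\ge1$; otherwise $B(p,1)$ and $B(q,1)$ each meet a square and (a) applies. Hence $\int d(p,p+w)\,dp\ll E$ for $|w|\le1$. By the triangle inequality this integral is $O(\ell E)$ for $|w|\le10\ell$. Now integrate over $w$. The term $e$ contributes $O(\ell^2E)$.
\end{proof}

Keller \cite{Kel} showed that, in a tiling by translates of a unit cube, any two centres differ by an integer in some coordinate. The second fact is a stable planar version.

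\begin{lem}\label{keller}
Let $p,p'$ be simple points with $|p-p'|\le3\ell$, and let $z=c(p')-c(p)$. Then
\[
\|z\cdot u(p)\|\;\|z\cdot v(p)\|\ll G(p).
\]
\end{lem}

\begin{proof}
Turn every square $S$ about its centre until it is parallel to $S(p)$. This changes its indicator function by $O(d(S,S(p)))$ in $L^1$. Let $\tilde e$ be the function $e$ of the new family, and put $\varepsilon=\int_{B(p,9\ell)}\tilde e$. The sum $\sum_{S\ni q}d(S,S(p))$ equals $d(p,q)$ at simple points $q$, and is at most $2e(q)$ at almost all others. Integrating it over $B(p,10\ell)$ gives $\varepsilon\ll G(p)$.

From now on use the new family, with $u(p)$ horizontal and $v(p)$ vertical. On a horizontal or vertical line the squares cut out unit intervals. If $t_0\le\dots\le t_k$ are the initial points of consecutive intervals, then
\begin{equation}\label{line}
\sum_{i<k}|t_{i+1}-t_i-1|\le\int_{t_0}^{t_k+1}\tilde e .
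\end{equation}
Indeed, each term is the length of a gap or of the overlap of a consecutive pair, and a point in $j\ge1$ of the intervals lies in $j-1$ such overlaps.

Put $a=\|z\cdot u(p)\|$ and $b=\|z\cdot v(p)\|$. We show $ab\le2\varepsilon$, and for this we may assume $\varepsilon<b/4$. Call the two given squares $S,S'$, in such an order that their lower sides are at heights $0$ and $k+f$, with $k\ge0$ an integer and $b\le f\le1-b$. We work in their bounding rectangle enlarged by $2$ on each side, which lies in $B(p,9\ell)$.

Within this rectangle, some vertical line through $S$ has $\int\tilde e\le\varepsilon$, and so does some vertical line through $S'$. By \eqref{line}, the first meets squares $S_0=S,S_1,\dots,S_k$ and the second meets squares $S'_0,\dots,S'_k=S'$, where the lower sides of $S_j$ and $S'_j$ have heights within $\varepsilon$ of $j$ and $j+f$.

Consider the chain $S_0,S'_0,S_1,S'_1,\dots,S_k,S'_k$. Both $S_j$ and $S'_j$ span the heights $[j+f+\varepsilon,\,j+1-\varepsilon]$. Both $S'_j$ and $S_{j+1}$ span the heights $[j+1+\varepsilon,\,j+1+f-\varepsilon]$. These ranges do not overlap, and each has length at least $b/2$. On every horizontal line in such a range, \eqref{line} shows that $\int\tilde e$ is at least the distance to $\Z$ of the horizontal offset of the two squares. Integrating over the ranges and summing along the chain gives $ab/2\le\varepsilon$.
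\end{proof}

The third fact describes one step up a column of squares. Define
\[
Vp=p+v(p),\qquad \eta(p)=(p-c(p))\cdot v(p)+\tfrac12 .
\]
So $V$ is a piecewise translation, and $\eta(p)$ is the height of $p$ above the lower side of its own square. Let $H$ be the set of $p\in[0,x]\times[-1,x]$ with $|\theta(p)|\le1/10$.

\begin{lem}\label{step}
There is a function $g\ge0$ on $H$ with $\int_Hg\ll E$ such that $V$ is injective on $\{g<1\}$, and every $p$ with $g(p)<1$ has the following properties.
\begin{enumerate}[\rm(a)]
\item The points $p$ and $Vp$ are simple, and $0\le(Vp)_1\le x$.
\item $|\theta(Vp)-\theta(p)|+|\eta(Vp)-\eta(p)|\le g(p)$.
\item In a covering, $\eta(Vp)\ge\eta(p)\cos(\theta(Vp)-\theta(p))$.
\end{enumerate}
\end{lem}

\begin{proof}
Partition the plane into unit grid cells. Let $Z$ be a cell that meets $H$, let $z$ be its centre, and put $\varepsilon=\varepsilon(z)$. These numbers sum to $O(E)$, so it suffices to arrange $\int_{Z\cap H}g\ll\varepsilon$. If $\varepsilon$ exceeds a small absolute constant, put $g=1$ on $Z\cap H$.

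Otherwise call a square \emph{near} if it meets $B(z,5)$. There are $O(1)$ near squares, and one has tilt at most $1/10$ in absolute value. By Lemma \ref{tilt}, their tilts differ by $O(\varepsilon)$ as real numbers. Put $g(p)=1$ in the following four cases, each of which adds a set of measure $O(\varepsilon)$.

1) $p$ or $Vp$ is not simple. The measure bound holds because $V$ uses only $O(1)$ translations on $Z$.

2) $Vp=Vp'$ for a simple $p'\ne p$. Then $S(p')$ is near and differs from $S(p)$, and $|p-p'|=|v(p)-v(p')|\ll\varepsilon$. So $p$ is within $O(\varepsilon)$ of the boundary of $S(p)$.

3) $(Vp)_1\notin[0,x]$. Then an exterior square is near, so $|\theta(p)|\ll\varepsilon$, and $p_1$ is within $O(\varepsilon)$ of $0$ or $x$.

4) The line through $p$ and $Vp$ meets a near square without crossing both its lower and its upper side. For each choice of this square and of $S(p)$, such lines fill two strips of width $O(\varepsilon)$.

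For the remaining $p$, put $\Delta=\theta(Vp)-\theta(p)$ and $g(p)=2|\Delta|+\int_0^1e(p+tv(p))\,dt$. This has integral $O(\varepsilon)$. Injectivity and (a) follow from the exclusion of 1)--3). By the exclusion of 4), a square that meets the segment from $p$ to $Vp$ cuts a chord of length at least $1$ from its line. It therefore contains $p$ or $Vp$, and is one of the two distinct squares $S(p)$, $S(Vp)$. These contain pieces of the segment of lengths $1-\eta(p)$ and $\eta(Vp)/\cos\Delta$. Hence
\[
\frac{\eta(Vp)}{\cos\Delta}-\eta(p)=\int_0^1\bigl(M(p+tv(p))-1\bigr)\,dt,
\]
which gives (b) and (c).
\end{proof}

Finally we iterate $V$. Let $\Sigma$ be the set of simple points of $[0,x]\times(-1,0)$. Then $|\Sigma|\ge x-E$, and every $q\in\Sigma$ has $\theta(q)=0$ and $\eta(q)=q_2+1$. Follow the \emph{orbit} $q,Vq,V^2q,\dots$ up to the first index $m=m(q)$ at which
\[
(V^mq)_2>x\qquad\text{or}\qquad \sum_{k<m}g(V^kq)>1/\ell .
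\]
Let $N(q)$ be the value of this sum. By Lemma \ref{step} and induction, $V^kq\in H$ for $k<m$. So the definition makes sense, and $m\le2x$.

The map $(q,k)\mapsto V^kq$, for $k<m(q)$, is injective. Indeed, if $V^kq=V^{k'}q'$ with $k\le k'$, then $q=V^{k'-k}q'$ by Lemma \ref{step}, and only the first point of an orbit has negative height. As $V$ is a piecewise translation, this map also preserves measure. Consequently
\begin{equation}\label{N}
\int_\Sigma N\le\int_Hg\ll E .
\end{equation}

Call the orbit \emph{regular} if $N(q)\le1/\ell$. Its last point $q^*=V^mq$ is then a simple point of an exterior square just above $Q$, so $\theta(q^*)=0$ and $\eta(q^*)=q^*_2-x$. Its $m-1\ge x-1$ intermediate points lie in $Q$. Along it, $|\theta|\le N(q)$, and $\eta$ varies by at most $N(q)$. For $p=V^kq$ on a regular orbit put
\[
F(p)=\sum_{k\le j<m}\bigl(1-\cos\theta(V^jq)\bigr),
\]
so that $q_2^*=p_2+(m-k)-F(p)$. Taking $k=0$ gives
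\begin{equation}\label{whole}
F(q)=m-1-x+\eta(q)-\eta(q^*).
\end{equation}
For general $k$ we use $\eta(p)=p_2-c_2(p)+\frac12+O(|\theta(p)|)$ and obtain
\begin{equation}\label{centre}
\|c_2(p)-x-\tfrac12-F(p)\|\ll N(q).
\end{equation}

\section{Packing Waste Problem}

We treat the lower bound first. Assume $s\ge x^{-1/4}$ and take $\ell=(x/s)^{1/5}$. Then
\[
x^{1/5}\le\ell\le x^{1/4},\qquad 1/\ell\le s,\qquad x\ell^{-2}=x^{3/5}s^{2/5}.
\]
The proof compares two estimates for
\[
U=\int_{\{p\in Q:\ |\theta(p)|\le\ell^{-2}\}}\theta(p)^2\,dp .
\]

\begin{thm}\label{lower}
There is an absolute constant $\kappa>0$ such that the following hold for $s\ge x^{-1/4}$.
\begin{enumerate}[\rm(i)]
\item $W(x)\gg\min\{xr,\ x^{3/5}s^{2/5}\}$.
\item Every packing with $E\le\kappa x\min\{r,\ell^{-2}\}$ has $U\ge xs/10$.
\item Every packing and every covering has $U\ll xE\ell^{-3}+\ell E+x\ell^{-4}$.
\end{enumerate}
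\end{thm}

\begin{proof}
(i) Suppose a packing has $E\le\kappa'x\min\{r,\ell^{-2}\}$, where $\kappa'\le\kappa$. By (ii) and (iii),
\[
xs\ll\kappa'x^2\ell^{-5}+\kappa'x\ell^{-1}+x\ell^{-4}\le(2\kappa'+\ell^{-3})\,xs .
\]
This is false when $\kappa'$ is a small enough constant and $x$ is large.

(ii) By \eqref{N}, the points of $\Sigma$ with $N(q)\ge\min\{r,\ell^{-2}\}$ have measure $O(\kappa x)$. For small $\kappa$ the other points have measure at least $x/10$. Let $q$ be one of them. Its orbit is regular. Since $F(q)\ge0$, equation \eqref{whole} gives $m-1\ge x-N(q)>\lfloor x\rfloor$. Hence $m-1\ge x+s$, and \eqref{whole} now gives
\begin{equation}\label{forced}
\sum_{k<m}\theta(V^kq)^2\ge2F(q)\ge2(s-\ell^{-2})\ge s .
\end{equation}
The term $k=0$ vanishes. The other points lie in $Q$ and have $|\theta|\le\ell^{-2}$. Since $(q,k)\mapsto V^kq$ is injective and preserves measure, integration over $q$ proves (ii).

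(iii) Let $\mathcal P$ be the set of pairs $(p,p')\in Q^2$ with $|p-p'|\le3\ell$. For $i=1,2$ put
\[
\delta_i(p,p')=\min\{\|c_i(p)-c_i(p')\|,\ 1/\ell\}
\]
if both points are simple, and $\delta_i=1/\ell$ otherwise. Let $\delta=\delta_1+\delta_2$.

1) We first show that nearby centres usually differ by almost an integer vector:
\begin{equation}\label{pairs}
\iint_{\mathcal P}\delta\ll\ell^2(xE+x/\ell).
\end{equation}
A quarter turn about the centre of $Q$ preserves the exterior tiling and exchanges $\delta_1$ with $\delta_2$. So it suffices to treat $\delta_2$.

Let $\Omega$ be the set of points of $Q$ on regular orbits. By \eqref{N}, the starting points of these orbits have measure at least $x-O(\ell E)$. Each such orbit has at least $x-1$ points in $Q$, so $|Q\setminus\Omega|\ll x+x\ell E$. For $p\in\Omega$ let $N(p)=N(q)$, where $q$ starts the orbit through $p$. On $Q\setminus\Omega$ put $N=1/\ell$. By \eqref{N} and $m\le2x$,
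\begin{equation}\label{NQ}
\int_QN\ll xE+x/\ell .
\end{equation}

Next we average over pairs of trajectories, a device familiar from the theory of rough flows \cite{CD}. For $(p,p')\in\mathcal P\cap\Omega^2$, let $k=k(p,p')$ be the first index at which one of $V^kp$, $V^kp'$ is the last point of its orbit, or $|V^kp-V^kp'|>4\ell$. Put
\[
D(p,p')=\sum_{j<k}|\theta(V^jp)-\theta(V^jp')|=\sum_{j<k}d(V^jp,V^jp'),
\]
and put $D=0$ on the other pairs. For fixed $j$, the map $(p,p')\mapsto(V^jp,V^jp')$ is injective and preserves measure on the pairs with $k(p,p')>j$. Its image consists of pairs at distance at most $4\ell$. Lemma \ref{tilt}(b) therefore gives
\begin{equation}\label{D}
\iint_{\mathcal P}D\le2x\int G\ll x\ell^3E .
\end{equation}

We claim that, on $\mathcal P$,
\begin{equation}\label{point}
\delta_2(p,p')\ll N(p)+N(p')+D(p,p')/\ell .
\end{equation}
This is trivial if a point is outside $\Omega$ or if $D\ge1$. Otherwise $|V^kp-V^kp'|\le3\ell+D<4\ell$. So one orbit ends at step $k$, and the other has $O(\ell)$ steps left. All tilts on both orbits are at most $1/\ell$ in absolute value, and in this range the cosine has Lipschitz constant at most $1/\ell$. Hence
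\[
|F(p)-F(p')|\le D/\ell+O\bigl(\ell N(p)^2+\ell N(p')^2\bigr)\ll D/\ell+N(p)+N(p').
\]
With \eqref{centre}, this proves \eqref{point}. Then \eqref{pairs} follows from \eqref{NQ}--\eqref{point}.

2) Let $p\in Q$, and suppose $\theta=\theta(p)$ satisfies $|\theta|\le\ell^{-2}$. Since $x\ge4\ell$, there is an $\ell\times\ell$ square of points $p'\in Q$ with $\ell\le|p'_i-p_i|\le2\ell$ for $i=1,2$. We claim that each of them satisfies
\begin{equation}\label{rigid}
\ell^2\theta^2\ll\delta(p,p')/\ell+G(p).
\end{equation}
If $\delta\ge\ell|\theta|/4$, this follows from $\ell|\theta|\le1/\ell$. Otherwise $\delta<1/\ell$, so both points are simple and $z=c(p')-c(p)$ is within $\delta$ of a vector $n\in\Z^2$. Here $\ell-2\le|n_i|\le2\ell+2$, and
\[
n\cdot u(p)=n_1+n_2\theta+O(\ell\theta^2),\qquad n\cdot v(p)=n_2-n_1\theta+O(\ell\theta^2).
\]
We have $|n_i\theta|\le3/\ell$, $\ell\theta^2\le|\theta|/\ell$ and $\delta<\ell|\theta|/4$. Thus $\|z\cdot u(p)\|$ and $\|z\cdot v(p)\|$ are both at least $\ell|\theta|/2$, and Lemma \ref{keller} gives \eqref{rigid}.

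3) Integrate \eqref{rigid} over $p'$ and $p$. By \eqref{pairs} and Lemma \ref{tilt}(b),
\[
\ell^4U\ll\ell(xE+x/\ell)+\ell^5E,
\]
which is (iii).
\end{proof}

We turn to the matching upper bound. For $s$ bounded away from $0$ it is the theorem of \cite{Bui,Mc}. We give a proof that tracks $s$ and carries over to coverings. The reduction to strips is that of \cite{EG}. The third shape below is a version of the quadrilaterals of \cite{Bui,Mc}, and stacking them with slowly changing slopes follows \cite{Bui}.

Let $\sigma\in\{s,s+1\}$ satisfy $\sigma\ge x^{-1/4}$. Let $K$ be a large absolute constant, fixed below, and let $\tau>0$ be sufficiently small in terms of $K$.

\begin{description}
\item[Type 1.] $T_1$ is a rectangle of length between $x/2$ and $x$ and of width $b=h-\sigma$, where $h=\lceil x^{4/5}\sigma^{1/5}\rceil$.
\item[Type 2.] $T_2$ is a trapezoid $\{\tau^2p_2\le p_1\le X,\ 0\le p_2\le Y\}$ with $Y\le\tau^{-3}/8$, $X-\tau^2Y\ge3\tau^{-2}$ and $X\ll\tau^{-2}$.
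\item[Type 3.] Take $\varphi\in[\tau,2\tau]$, an integer $J\in[\tau^{-2}/2,\,2\tau^{-2}]$, and $\alpha,\beta\in[K\tau,2K\tau]$. Put
\[
\lambda=\frac{\varphi^2}{2\tau^2}\in[\tfrac12,2],\quad\varphi'=\varphi-\lambda^2\tau^2,\quad I=\lceil J/\lambda\rceil,\quad w=I+\alpha,\quad y=\frac{J+\beta}{1-\lambda\tau^2}.
\]
$T_3$ is the quadrilateral whose left, right, bottom and top sides lie on the lines
\[
p_1=\tau^2p_2,\qquad p_1=w,\qquad p_2=\varphi p_1,\qquad p_2=y+\varphi'(p_1-\tau^2y).
\]
\end{description}

\begin{thm}\label{upper}
These shapes satisfy
\begin{enumerate}[\rm(i)]
\item $W(T_1)\ll x^{3/5}\sigma^{2/5}$;
\item $W(T_2)\ll\tau^{-2}$;
\item $W(T_3)\ll\tau^{-1}$.
\end{enumerate}
Consequently $W(x)\ll\min\{xr,\ x^{3/5}\sigma^{2/5}\}$.
\end{thm}

\begin{proof}
As $x-b$ is an integer, $Q$ splits into a square of integer side and two Type 1 rectangles. Also $W(x)\le x^2-\lfloor x\rfloor^2\le2xr$. So the last assertion follows from (i).

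(i) Since $\sigma h$ is large and $\sigma/h$ is small, the intermediate value theorem shows that, for either sign, the equation
\begin{equation}\label{strip}
h\cos\psi\pm\sin\psi=b
\end{equation}
has a root $\psi$ between $\sqrt{\sigma/h}$ and $2\sqrt{\sigma/h}$. Take the plus sign and put $\tau=\sqrt{\tan\psi}\asymp(\sigma/x)^{1/5}$. Cut $T_1$ by parallel lines at unit distance, making the angle $\psi$ with its short sides. Each parallelogram between consecutive lines holds a $1\times h$ stack of squares, with waste $\tau^2$.

At each end leave a trapezoid whose shorter base has length in $[3\tau^{-2},3\tau^{-2}+2]$. Its other base is longer by $b\tau^2\ll\tau^{-2}$. Cuts parallel to the bases divide it into $O(1+b\tau^3)$ pieces congruent to Type 2 trapezoids. By (ii),
\[
W(T_1)\ll x\tau^2+b\tau+\tau^{-2}\ll x^{3/5}\sigma^{2/5},
\]
where the bound on $\tau^{-2}$ uses $\sigma\ge x^{-1/4}$.

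(ii) Call $t$ \emph{admissible} if $X-\tau^2t\in\Z+[K\tau,2K\tau]$. The admissible numbers form intervals of length $K/\tau$, repeated with period $\tau^{-2}$. Start with an admissible $t_0\in[0,\tau^{-2}]$, with $\varphi_0=2\tau$, and with $\beta=K\tau$.

Given $t_k$ and $\varphi_k$, put $\lambda_k=\varphi_k^2/(2\tau^2)$, and choose an integer $J_k$ for which
\[
t_{k+1}=t_k+\frac{J_k+\beta}{1-\lambda_k\tau^2}
\]
lies in the next admissible interval. This is possible because the candidates are less than $2$ apart, and it gives $J_k=\tau^{-2}+O(\tau^{-1})$. Choose $\alpha_k\in[K\tau,2K\tau]$ congruent to $X-\tau^2t_k$ modulo $1$. Let $P_k$ be the Type 3 shape with parameters $\varphi_k,J_k,\alpha_k,\beta$, translated by $(\tau^2t_k,t_k)$, and put $\varphi_{k+1}=\varphi_k'$. Stop, and discard $P_k$, as soon as $t_{k+1}>Y-\tau^{-2}$.

Since $t_{k+1}-t_k\ge\tau^{-2}/2$, only indices $k\le1/(4\tau)$ occur. Each step lowers the slope by at most $4\tau^2$, so $\varphi_k\in[\tau,2\tau]$ as required.

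The left sides of the $P_k$ follow one another along the slanted side of $T_2$, and the top line of $P_k$ is the bottom line of $P_{k+1}$. Their widths are at most $3\tau^{-2}$. Thus they lie in $T_2$ and do not overlap. Their right sides have abscissae in $X+\Z$. Consecutive abscissae differ by $O(\tau^{-1})$, because $\lambda_{k+1}-\lambda_k=O(\tau)$ and $J_{k+1}-J_k=O(\tau^{-1})$.

Let $R$ be the rest of $T_2$. Apart from segments on the lines $p_1\in X+\Z$, its boundary consists of $O(1)$ segments of length $O(\tau^{-2})$, and of $O(\tau^{-1})$ ledges of length $O(\tau^{-1})$. So the boundary enters the interiors of only $O(\tau^{-2})$ cells of the grid $(X,0)+\Z^2$, and
\begin{equation}\label{rest}
W(R)\ll\tau^{-2},\qquad W'(R)\ll\tau^{-2}.
\end{equation}
By (iii), the $O(\tau^{-1})$ shapes $P_k$ add a waste of $O(\tau^{-2})$.

(iii) Until $K$ is fixed, the implied constants do not depend on it; we use only $|\alpha|,|\beta|\le1$.

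1) Since $y-\lambda w=O(1)$,
\begin{equation}\label{area}
\begin{split}
|T_3|&=wy-\tfrac12\tau^2(\lambda^2w^2+y^2)+O(\tau^{-1})\\
&=wy(1-\lambda\tau^2)+O(\tau^{-1})=(I+\alpha)(J+\beta)+O(\tau^{-1}).
\end{split}
\end{equation}

2) Put $\gamma=\sqrt{1+\varphi'^2}=1+\lambda\tau^2+O(\tau^3)$, and define column and row coordinates by
\[
\xi_C=p_1-\alpha,\quad\zeta_C=p_2-\varphi p_1,\quad
\xi_R=\frac{\gamma(p_1-\tau^2p_2)}{1-\tau^2\varphi'},\quad
\zeta_R=J+\frac{p_2-y-\varphi'(p_1-\tau^2y)}{\gamma}.
\]
Then $T_3=\{\xi_R\ge0,\ \xi_C\le I,\ \zeta_C\ge0,\ \zeta_R\le J\}$. All points considered below have $|p|\ll\tau^{-2}$, and for these expansion gives
\begin{equation}\label{coords}
\begin{aligned}
\xi_R-\xi_C&=\alpha-\tau^2(p_2-\lambda p_1)+O(\tau),\\
\zeta_R-\zeta_C&=-\beta-\lambda\tau^2(p_2-\lambda p_1)+O(\tau).
\end{aligned}
\end{equation}
In particular both differences are $O(1)$.

The strips $i\le\xi_C\le i+1$ and $j\le\zeta_R\le j+1$ have width $1$. Cut the former into unit squares $C_{ij}$, numbered upwards, so that $C_{i0}$ touches the bottom line from above. Cut the latter into unit squares $R_{ij}$, numbered rightwards, so that $R_{0j}$ touches the left line from the right. This gives two tilings of the plane. A point interior to both $R_{ij}$ and $C_{i'j'}$ satisfies
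\begin{equation}\label{floors}
i=\lfloor\xi_R+O(\tau)\rfloor,\quad j=\lfloor\zeta_R\rfloor,\quad i'=\lfloor\xi_C\rfloor,\quad j'=\lfloor\zeta_C+O(\tau)\rfloor .
\end{equation}

Suppose that exactly one of $j\ge\lambda i$ and $j'\ge\lambda i'$ holds. Both $j-\lambda i$ and $j'-\lambda i'$ equal $\zeta_C-\lambda p_1+O(1)$, so this quantity is $O(1)$. Hence $p_2-\lambda p_1=O(\tau^{-1})$, and \eqref{coords} becomes
\begin{equation}\label{seam}
\xi_R-\xi_C=\alpha+O(\tau),\qquad\zeta_R-\zeta_C=-\beta+O(\tau).
\end{equation}
Fix $K$ so large that $K\tau$ exceeds the combined errors in \eqref{floors} and \eqref{seam}. Under our supposition we then have $i\ge i'$ and $j\le j'$.

3) For $0\le i<I$ and $0\le j<J$, select $R_{ij}$ if $j\ge\lambda i$, and $C_{ij}$ otherwise. If selected squares $R_{ij}$ and $C_{i'j'}$ overlapped, 2) would give $j'\ge j\ge\lambda i\ge\lambda i'$, a contradiction.

A selected $R_{ij}$ respects the left and top lines by construction. By \eqref{coords} it can violate the bottom line only if $j=O(1)$, and the right line only if $i\ge I-O(1)$. As $j\ge\lambda i$, the pair $(i,j)$ is then within $O(1)$ of $(0,0)$ or $(I,J)$. Likewise a selected $C_{ij}$ respects the bottom and right lines, and can leave $T_3$ only if $i=O(1)$ or $j\ge J-O(1)$. As $j<\lambda i$, the same conclusion follows. So $T_3$ holds $IJ-O(1)$ squares, and \eqref{area} gives (iii).
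\end{proof}

Theorem \ref{lower}, and Theorem \ref{upper} with $\sigma=s$, prove the first half of \eqref{main}.

\section{Covering Waste Problem}

Two things change for coverings. The lower bound no longer deteriorates as $r\to0$, and the rows and columns of the construction have to overlap. Accordingly, in this section a Type 3 shape has $\alpha,\beta\in[-2K\tau,-K\tau]$.

\begin{thm}\label{cover}
For coverings the following hold.
\begin{enumerate}[\rm(i)]
\item If $s\ge x^{-1/4}$, then $W'(x)\gg x^{3/5}s^{2/5}$.
\item $W'(T_1)\ll x^{3/5}\sigma^{2/5}$ and $W'(T_2)\ll\tau^{-2}$.
\item $W'(T_3)\ll\tau^{-1}$.
\end{enumerate}
Consequently $W'(x)\ll x^{3/5}$ for all large $x$, and $W'(x)\asymp x^{3/5}s^{2/5}$ when $s\ge x^{-1/4}$.
\end{thm}

\begin{proof}
The last assertion follows from (i), (ii) and the dissection of $Q$ used before, taking $\sigma=s+1$ and $\sigma=s$ respectively.

(i) Let $\ell=(x/s)^{1/5}$, and suppose a covering has $E\le\kappa'x\ell^{-2}$ with $\kappa'$ small. The points $q\in\Sigma$ with $\eta(q)\le1/5$ have measure at least $x/5-E$. By \eqref{N}, those that also have $N(q)\le\ell^{-2}$ have measure at least $x/10$.

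The orbit of such a point is regular, and $\eta\le1/4$ along it. Write $\theta_k=\theta(V^kq)$, so that $\theta_0=\theta_m=0$. Applying $|a-a'|^2\le2|a-a''|^2+2|a'-a''|^2$ to the unit vectors with arguments $\theta_{k+1},\theta_k,0$ gives
\[
1-\cos(\theta_{k+1}-\theta_k)\le2(1-\cos\theta_{k+1})+2(1-\cos\theta_k).
\]
By Lemma \ref{step}(c),
\[
\eta(q)-\eta(q^*)\le\frac14\sum_{k<m}\bigl(1-\cos(\theta_{k+1}-\theta_k)\bigr)\le F(q).
\]
Now \eqref{whole} gives $m-1\ge x$. Since $m$ is an integer, $m-1\ge x+s$, however small $r$ may be. Thus \eqref{forced} holds, and $U\ge xs/10$. But Theorem \ref{lower}(iii) gives $U\ll(2\kappa'+\ell^{-3})xs$, a contradiction for small $\kappa'$ and large $x$.

(ii) For $T_1$, take the minus sign in \eqref{strip}. Each parallelogram is then covered by a $1\times h$ stack with waste $\tau^2$, and the end trapezoids are divided as before. For $T_2$, repeat the dissection in Theorem \ref{upper}(ii), with $\beta=-K\tau$ and with $[-2K\tau,-K\tau]$ in place of $[K\tau,2K\tau]$. Then apply \eqref{rest} and part (iii).

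(iii) Keep the coordinates and strips of Theorem \ref{upper}(iii). Place $C_{i0}$ so that its lower side touches the bottom line from below, and $R_{0j}$ so that its left side touches the left line from the left. This moves the squares by $O(\tau)$, so \eqref{area}--\eqref{seam} remain valid. Since $\alpha,\beta\le-K\tau$, for large $K$ the conclusion of step 2) becomes $i\le i'$ and $j\ge j'$. Select $IJ$ squares by the same rule as before.

Almost every point of $T_3$ is interior to some $R_{ij}$ and some $C_{i'j'}$. By construction $i\ge0$, $j<J$, $i'<I$ and $j'\ge0$. We cannot have both $j<\lambda i$ and $j'\ge\lambda i'$, since step 2) would then give $j\ge j'\ge\lambda i'\ge\lambda i$. If $j\ge\lambda i$, then $j\ge0$ and $i<J/\lambda\le I$, so $R_{ij}$ is selected. If $j'<\lambda i'$, then $i'>0$ and $j'<\lambda(I-1)<J$, so $C_{i'j'}$ is selected. The union of the selected squares is closed, so it contains $T_3$. Now \eqref{area} gives (iii).
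\end{proof}

This completes the proof of \eqref{main}, and it answers Soifer's question.

\begin{cor}
The least number of unit squares that can cover some square of side greater than the integer $n$ is $n^2+\Theta(n^{3/5})$.
\end{cor}

\begin{proof}
Such a family covers a square of side $n+r$ for some $0<r\le1/2$, so Theorem \ref{cover}(i) gives the lower bound. For the upper bound apply Theorem \ref{cover} with $x=n+1/n$.
\end{proof}

\end{document}
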